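\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{corD}{Corollary~D}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\kk{{\mathbf k}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\HH{{\mathrm H}}
\def\m{{\mathfrak m}}
\def\s{\sigma}
\def\D{\Delta}
\def\la{\lambda}
\def\dto{\dashrightarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Degree growth beyond monomial maps]{Degree growth beyond monomial maps:\\ a growth gap and a spectral gap}
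\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an unbounded degree sequence of a rational self-map of complex projective space is never $o(n/\log n)$, in any dimension and codimension. Its growth exponent is therefore at least one, which is optimal. We also show that, in the absence of resonance, the normalized pullbacks by the iterates of any dominant meromorphic map converge on cohomology to an operator of rank one.
\end{abstract}

\maketitle

\section{Introduction}

The complexity of a dominant rational map $f:\P^d\dto\P^d$, defined over $\C$, is measured by its degrees $\deg_k(f)=f^*H^k\cdot H^{d-k}$, where $H$ is the hyperplane class. The sequence $\deg_k(f^n)$ is submultiplicative, and its exponential rate $\la_k$ is the \emph{$k$-th dynamical degree}. We are concerned with the finer behaviour of this sequence.

For the monomial map defined by an integer matrix $A$, Favre and Wulcan~\cite[Theorem~A]{FW}, and independently Lin~\cite{L}, proved that $\deg_k(f^n)\asymp\|\wedge^kA^n\|$. Thus
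\begin{equation}\label{eq:model}
\deg_k(f^n)\asymp n^r\la_k^n\quad\text{for some integer }r\ge0 .
\end{equation}
Whether this persists for all rational maps is unknown, even for $k=1$ and $\la_1=1$; see \cite[Question~9.6]{HP} and \cite[Conjecture~2]{S}. Hu~\cite{Hu} recently obtained the general upper bound $\deg_k(f^n)=O(n^{2k(d-k)}\la_k^n)$. In the other direction, \eqref{eq:model} predicts that unbounded degrees grow at least linearly. This is part of a question of Cantat \cite[Question~3.2]{C}, and is left open in~\cite{Hu}. Our main result confirms it along a subsequence, up to a logarithm.

\begin{thmA}
Let $f:\P^d\dto\P^d$ be a dominant rational map over $\C$, and let $1\le k\le d-1$. If
\[
\deg_k(f^n)=o(n/\log n),
\]
then all the degree sequences of $f$ are bounded.
\end{thmA}

Combining this with Hu's upper bound, we get the following.

\begin{corB}
Let $f$ and $k$ be as above, with $\la_k=1$. Then either $\deg_k(f^n)$ is bounded, or
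\[
1\le\limsup_{n\to\infty}\frac{\log\deg_k(f^n)}{\log n}\le 2k(d-k).
\]
\end{corB}

The lower bound is attained for all $d$ and $k$ by the monomial map of a transvection. For $d=2$, Theorem~A follows from the classification of Diller and Favre~\cite{DF}. In higher dimensions, Urech~\cite{U} obtained a lower bound of order $n^{1/d}$ for polynomial maps, and Cantat and Xie~\cite{CX} obtained a much slower one for all birational maps. Lonjou and Urech~\cite{LU} proved a linear bound for maps that are not pseudo-regularizable, a class which contains no polynomial automorphism. To our knowledge, no general bound with an exponent independent of $d$ was known.

We do not prove \eqref{eq:model} in general, nor the estimate $\deg_k(f^n)\ge cn$ for unbounded degrees. Remark~\ref{rmk:log} explains where the logarithm is lost.

\medskip

Our second result concerns the non-resonant case
\begin{equation}\label{eq:gap}
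\la_k^2>\la_{k-1}\la_{k+1}.
\end{equation}
For monomial maps satisfying \eqref{eq:gap}, Favre and Wulcan showed that $\deg_k(f^n)/\la_k^n$ converges exponentially fast, and that $\la_k^{-n}(f^n)^*$ converges to an operator of rank one on the cohomology of all toric models \cite[Theorem~D and Section~7]{FW}. Hu~\cite{Hu} extended the first statement to arbitrary maps. We extend the second.

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $d$. Let $\HH^k$ be the direct limit of the spaces $H^{k,k}(X',\R)$ over all K\"ahler modifications $X'\to X$. A dominant meromorphic map $f:X\dto X$ acts functorially on $\HH^k$, and we set $\deg_k(f)=f^*\omega^k\cdot\omega^{d-k}$.

\begin{thmC}
Let $f:X\dto X$ be dominant and meromorphic, and assume \eqref{eq:gap} for some $1\le k\le d-1$. Then there are linear forms $\theta^-$ on $\HH^k$ and $\theta^+$ on $\HH^{d-k}$, with $\theta^-(\omega^k)>0$ and $\theta^+(\omega^{d-k})>0$, such that
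\[
(f^n)^*\alpha\cdot\beta=\la_k^n\,\theta^-(\alpha)\,\theta^+(\beta)
+O\Big(\sqrt{\deg_{k-1}(f^n)\deg_{k+1}(f^n)}\Big)
\]
for all $\alpha\in\HH^k$ and $\beta\in\HH^{d-k}$. Moreover, $\theta^-\circ f^*=\la_k\theta^-$ and $\theta^+\circ f^*=(\la_d/\la_k)\,\theta^+$.
\end{thmC}

The error has exponential rate $\sqrt{\la_{k-1}\la_{k+1}}$. This is larger than the monomial rate in~\cite{FW}, but it is optimal in general~\cite{Hu}. For $k=1$, results of this type are due to Boucksom, Favre and Jonsson~\cite{BFJ}, Truong~\cite{T}, and Dang and Favre~\cite{DaF}.

\begin{corD}
If moreover $f$ is holomorphic, then $\la_k$ is a simple eigenvalue of $f^*$ on $H^{k,k}(X)$, and all other eigenvalues have modulus at most $\sqrt{\la_{k-1}\la_{k+1}}$.
\end{corD}

Hu and Jiang~\cite{HJ} had shown that the eigenvalues of modulus $\la_k$ are semisimple. By Corollary~D, an automorphism has \emph{simple action on cohomology}, as assumed for instance in \cite{BBR,LZ}, as soon as one dynamical degree exceeds all the others.

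\smallskip

Here is an outline of the proof of Theorem~A. After passing to a power, the iterates of $f$ are interpolated by a $p$-adic analytic flow on a small open set. This is a standard device \cite{A,P}, applied to degrees in~\cite{CX}. We observe that sublinear degree growth forces the flow to extend to an entire affine chart. If the degrees are unbounded, suitable flow lines degenerate, in the manner of Morgan and Shalen~\cite{MS}, to an invariant semivaluation. We would like to pass to its residue field and use induction on the dimension, but we can control degrees there only for an Abhyankar valuation. The main step is therefore to deform the flow lines until their limit is Abhyankar.

Theorem~C comes from a uniform inequality for closed forms. For products of $(1,1)$-classes, such inequalities were derived in \cite{HJ,Hu} from Ptolemy's inequality in Lorentzian spaces. We reach arbitrary classes by using a Lorentzian space of $(1,1)$-forms that need not be closed.

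\smallskip

Section~\ref{sec:prelim} collects the algebraic and $p$-adic tools. Section~\ref{sec:A} reduces Theorem~A to a statement on cocycles, which is proved in Section~\ref{sec:cocycle}. Sections~\ref{sec:rank} and~\ref{sec:inv}, which can be read independently, contain the proofs of Theorem~C and Corollary~D.

\section{Tame sequences and $p$-adic estimates}\label{sec:prelim}

All fields have characteristic zero. Until the end of Section~\ref{sec:cocycle}, absolute values and seminorms on rings are non-archimedean.

\subsection{Tame sequences}
A function $\delta:\Z\to[1,\infty)$ is \emph{slow} if $\delta(n\pm1)=O(\delta(n))$ and there are distinct integers $n_0,n_1,\dots$ with
\[
D(i):=\max_{l\le i}\delta(n_l)=o(i/\log i).
\]
In that case $n\mapsto\delta(ln)$ is slow for every $l\ge1$, as one sees by rounding the $n_i$ to multiples of $l$. Moreover,
\begin{equation}\label{eq:liminf}
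\liminf_{|n|\to\infty}\delta(n)/|n|=0 .
\end{equation}

Let $K/F$ be a finitely generated field extension. A sequence $(u_n)_{n\in\Z}$ in $K$ is \emph{tame over $F$} if, for some slow $\delta$, each $u_n$ is a polynomial over $F$ of degree $O(\delta(n))$ in a fixed finite subset of $K$.

\begin{lem}\label{lem:tame}
If $(u_n)$ is tame, this finite subset can be taken to be $\{u_{-m},\dots,u_m,1/g\}$, for some $m$ and some nonzero $g\in F[u_{-m},\dots,u_m]$.
\end{lem}

\begin{proof}
Choose $m$ such that $A_0=F[u_{-m},\dots,u_m]$ has fraction field $K'=F(u_n:n\in\Z)$. Let $A\supset A_0$ be the algebra generated by the given finite subset. By generic freeness, $A[1/g]$ is faithfully flat over $A'=A_0[1/g]$ for some $g$. Hence $u_n\in A[1/g]\cap K'=A'$.

The Rees algebra of the degree filtration of $A'$ has finite normalization. So there are finitely many absolute values $|\cdot|_i$ on $K'$, trivial on $F$, such that every $\phi\in A'$ has degree at most $C+\max_i\log^+|\phi|_i$. Extending them to $K$, we see that $\log^+|u_n|_i=O(\delta(n))$.
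\end{proof}

\subsection{Absolute values}
For an automorphism $\s$ we write $\D=\s-1$.

\begin{lem}\label{lem:padic}
Let $\s$ be an automorphism of a field $L$ finitely generated over $\Q$, and let $l\ge1$. After replacing $\s$ by a power, there are an odd prime $p$ and an absolute value $|\cdot|_0$ on $L$ with the following properties: $|p|_0=1/p$, the residue field has transcendence degree $\trdeg_\Q L$ over $\mathbb F_p$, and $|\D\phi|_0\le p^{-l}|\phi|_0$ for all $\phi\in L$.
\end{lem}

\begin{proof}
We argue as in~\cite{A}. Spread $\s$ out to a birational map of a smooth $\Z$-scheme with function field $L$, and reduce modulo a large prime $p$. By Hrushovski's theorem (see~\cite{V}), a dominant rational self-map over $\overline{\mathbb F}_p$ has a periodic orbit in any dense open set. Thus a power of $\s$ is an automorphism of the regular local ring $(\cO,\m)$ of a closed point, where $p\in\m\setminus\m^2$. A further power is trivial on the finite ring $\cO/\m^{l+1}$, and then $\D\m^i\subset\m^{i+l}$. Take $|\cdot|_0=p^{-\ord_\m}$.
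\end{proof}

By Abhyankar's inequality, for all subfields $F\subset L'\subset L$ the residual transcendence degree of $L'/F$ equals $\trdeg_FL'$. The next lemma is an inequality of Izumi type.

\begin{lem}\label{lem:BW}
Let $\cA=F[a_1,\dots,a_q]$ be a domain, with $F$ algebraically closed in its fraction field $L\ne F$. Let $|\cdot|_0$ be an absolute value on $L$ whose residual transcendence degree over $F$ is $\trdeg_FL$. For a multiplicative seminorm $y$ on $\cA$ equal to $|\cdot|_0$ on $F$, put $h(y)=1+\max_i\log^+|a_i|_y$. There is a constant $C$ such that
\[
|\phi|_y\le e^{CDh(y)}|\phi|_0
\]
for all such $y$, all $D\ge1$ and all $\phi\in\cA$ of degree at most $D$.
\end{lem}

\begin{proof}
Take a Noether normalization $F[T]\subset\cA$, and let $|\cdot|_j$ be the finitely many extensions of the Gauss norm to $L$. The $i$-th coefficient of the characteristic polynomial of $\phi$ lies in $F[T]$, has degree $O(D)$, and has Gauss norm at most $\max_j|\phi|_j^i$. Hence $|\phi|_y\le e^{CDh(y)}\max_j|\phi|_j$. It suffices to show that $|\phi|_j\le e^{CD}|\phi|_0$.

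If $\trdeg_FL\ge2$, weak approximation gives $\xi,\xi'\in L$ whose residues, for both $|\cdot|_0$ and $|\cdot|_j$, are algebraically independent over the residue field of $F$. By the Bertini lemma of Zariski, $F(\xi+c\xi')$ is algebraically closed in $L$ for some $c\in\Z$. Both absolute values induce the Gauss norm on this field, so we may use it in place of $F$. We are thus reduced to the function field of a geometrically integral curve, on which $\phi$ has $O(D)$ poles. The two absolute values lift to points of type~2 of a connected Berkovich curve. They are joined by a path of finite length, on which $\log|\phi|$ has slopes $O(D)$.
\end{proof}

\subsection{Mahler series}
Let $p$ be odd, let $r\ge p$, and put $\rho=rp^{-1/(p-1)}>r/p$. Consider sequences $a=(a(n))_{n\ge0}$ in a complete extension of $\Q_p$, with $\s$ acting as the shift. Put $a_i=(\D^ia)(0)$, so that $a(s)=\sum_ia_i\binom si$. The sequences with $|a_i|r^i\to0$ form a Banach algebra $\cM_r$ for the norm
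\[
\|a\|=\max_i|a_i|r^i,
\]
because $\binom si\binom sj$ is an integral combination of the $\binom sl$ with $l\le i+j$. The \emph{index} of $a\neq0$ is the largest $i$ at which the maximum is attained.

Each $a\in\cM_r$ is analytic on the disc $|s|\le\rho$. Its Gauss norm on this disc is multiplicative and equals $|a|_\rho=\max_i|a_i|\rho^i/|i!|$. Legendre's formula gives $r^i/(pi)\le\rho^i/|i!|\le r^i$ for $i\ge1$. Hence, for all $N\ge1$,
\begin{equation}\label{eq:norms}
|a(0)|\le|a|_\rho\le\|a\|\le\max\Big\{pN|a|_\rho,\ \max_{i\ge N}|a_i|r^i\Big\}.
\end{equation}

\begin{lem}\label{lem:index}
Let $b_0,\dots,b_q\in\cM_r$, and assume that each $b_i$ is zero or satisfies $\|b_i-b_i(0)\|<|b_i(0)|$. If $a$ has index at least $q$, then
\[
\Big\|\sum_ib_i\D^ia\Big\|=\|a\|\max_i|b_i(0)|r^{-i}.
\]
Otherwise $\|a\|\le r^q\max_{0\le n<q}|a(n)|$.
\end{lem}

\begin{proof}
The second assertion is clear. In the first, the inequality $\le$ holds because $\D$ has norm $1/r$. By the ultrametric inequality we may assume that the $b_i$ are constants. Let $\nu$ be the index of $a$, and let $l$ be the smallest integer maximizing $|b_l|r^{-l}$. The Mahler coefficient of order $\nu-l$ of $\sum b_i\D^ia$ is $\sum_ib_ia_{\nu-l+i}$. In this sum the term $i=l$ strictly dominates, which gives equality.
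\end{proof}

\section{Degree growth -- Proof of Theorem A}\label{sec:A}

Let $\s$ be an automorphism of a field $K$, and let $u\in K^*$. The \emph{cocycle} of $u$ is the sequence $(u_n)_{n\in\Z}$ defined by $u_0=1$ and $u_{n+1}=u\,\s(u_n)$. We deduce Theorem~A from the following result.

\begin{thm}\label{thm:cocycle}
Let $F\subset K$ be fields finitely generated over $\Q$, and let $\s$ be an automorphism of $K$ with $\s(F)=F$. Every cocycle that is tame over $F$ spans a finite dimensional $F$-vector space.
\end{thm}

Let $f$ be as in Theorem~A. Since $i\mapsto\log\deg_i(f^n)$ is concave, $f$ is birational and
\[
\min\{\deg_1(f^n),\deg_{d-1}(f^n)\}\le\deg_k(f^n).
\]
As $\deg_{d-1}(f^n)=\deg_1(f^{-n})$, the function $\delta(n)=\deg_1(f^n)$ is slow. It is enough to show that $\delta$ is bounded, and we may replace $f$ by an iterate.

Write $\s=f^*$, and let $\deg\phi$ be the degree of a rational function $\phi$ on $\P^d$. Then $\deg\s^n\phi\le\delta(n)\deg\phi$. Also $|v(\phi)|\le C_v\deg\phi$ for each divisorial valuation $v$.

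\subsection{An invariant set of divisors}
This step is the pseudo-regularization argument of \cite{CC,LU}. The map $f$ permutes the divisorial valuations. Let $S$ be the set of those given by hypersurfaces of $\P^d$. The set $S\setminus f^{-n}S$ consists of the hypersurfaces contracted by $f^n$. These divide the Jacobian, so there are at most $(d+1)\delta(n)$ of them. Computing the Picard number of a resolution of the graph in two ways shows that $f^n$ and $f^{-n}$ contract equally many hypersurfaces.

Since $S$ and $fS$ differ by a finite set, the indicator function of $S$ is constant on all but finitely many orbits. It is also eventually constant at each end of an infinite orbit. Its values at the two ends agree, since otherwise $(d+1)\delta(n)\ge|n|-O(1)$, contrary to \eqref{eq:liminf}. So $S$ differs by a finite set from an $f$-invariant set $S'$.

Choose a smooth projective model $X\to\P^d$ on which all elements of $S'$ are divisors. Let $B_i$ be the finitely many other prime divisors of $X$, and let $\cU$ be the group of rational functions whose divisor is supported on $\bigcup B_i$. As $f$ permutes $S'$, it induces automorphisms of the finitely generated groups $\cU/\C^*$ and $\Pic(X)/\sum\Z B_i$. Their $n$-th powers have norm $O(\delta(n))$. By \eqref{eq:liminf}, Kronecker's theorem and the Jordan form, both have finite order. We may assume that they are trivial.

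Let $\xi_1,\dots,\xi_e$ represent a basis of $\cU/\C^*$, and let $F$ be the algebraic closure of $\C(\xi_1,\dots,\xi_e)$ in $K=\C(X)$. Let $Y$ be the normalization in $F$ of the closure of the image of $(1:\xi_1:\dots:\xi_e)$. Each $\xi_i$ is an eigenvector of $\s$, so $\s$ induces an automorphism of $Y$. After iterating, it fixes each prime divisor $E$ of $Y$ occurring in the divisors of the $\xi_i$. The homomorphism $\ord=(\ord_E)_E$ on $F^*$ is then $\s$-invariant, and it is injective on $\cU/\C^*$.

\subsection{Construction of tame cocycles}
Let $H$ be the pullback to $X$ of the hyperplane at infinity. There is $u\in K^*$ with $\dv u=f^*H-H$ along $S'$. Its cocycle satisfies
\[
\dv u_n=(f^n)^*H-H+Z_n,\qquad Z_n\in\textstyle\sum\Z B_i .
\]
The class of $Z_n$ in $\Pic(X)$ is $O(\delta(n))$. So there is $c_n\in\cU$ such that $Z_n-\dv c_n$ has coefficients $O(\delta(n))$. Let $\phi$ be $1$ or an affine coordinate on $\P^d$. Then
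\begin{equation}\label{eq:poles}
\dv\big(u_n\s^n(\phi)/c_n\big)\ge-H-C\delta(n)\textstyle\sum B_i .
\end{equation}
All these data are defined over a field $\kk$ finitely generated over $\Q$, and from now on we use $\kk$ as the ground field. By \eqref{eq:poles}, the sequence $u_n\s^n(\phi)/c_n$ is tame over $\kk$. It need not be a cocycle, so we have to control $c_n$.

The cocycle $(u_n)$ is tame over $F$. By Theorem~\ref{thm:cocycle}, its $F$-span has a basis $u_0,\dots,u_{q-1}$. Let $J_n\in F^*$ be the determinant of $(u_n,\dots,u_{n+q-1})$ in this basis. Then $(J_n)$ is a cocycle, so $\ord J_n=n\ord J_1$.

Since $F$ is algebraically closed in $K$, some generalized Wronskian $\det(\partial_iu_j)$ is nonzero, the $\partial_i$ being $F$-linear differential operators on $K$. We have
\[
J_n/c_n^q=\det\big(\partial_i(u_{n+j}/c_n)\big)\big/\det(\partial_iu_j).
\]
The function $u_{n+j}/c_n=(u_n/c_n)\,\s^n(u_j)$ has degree $O(\delta(n))$. Hence so does $J_n/c_n^q$, and
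\[
q\ord c_n=n\ord J_1+O(\delta(n)).
\]
By \eqref{eq:liminf}, the integral vector $\ord J_1$ lies in the real span of $\ord\cU$. Thus $l\ord J_1=\ord c$ for some $l\ge1$ and $c\in\cU$. Up to a constant, $c_n^{ql}/c^n$ is then a Laurent monomial in the $\xi_i$ with exponents $O(\delta(n))$.

The cocycle of $(u\,\s(\phi)/\phi)^{ql}/c$ is, up to constants,
\[
\big(u_n\s^n(\phi)/c_n\big)^{ql}\cdot\phi^{-ql}\cdot c_n^{ql}/c^n .
\]
It is tame over $\kk$, so it has bounded degree by Theorem~\ref{thm:cocycle}. Dividing by the same cocycle for $\phi=1$, we find that $\deg\s^n\phi$ is bounded for every coordinate $\phi$. This proves Theorem~A.

\section{Tame cocycles -- Proof of Theorem~\ref{thm:cocycle}}\label{sec:cocycle}

In this section $d=\trdeg_FK$. We use induction on $d$, the case $d=0$ being trivial.

Extend $\s$ to $K(t)$ by $\s t=ut$, and put $x_n=\s^nt=u_nt$. The translates of a single linear relation among the $x_n$ would make their span finite dimensional. So we assume that \emph{the $x_n$ are linearly independent over $F$}, and seek a contradiction.

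\subsection{The flow}
Apply Lemma~\ref{lem:padic} to $K(t)$ with $l=d+5$, replacing $\s$ by a power. Next replace $K$ by $F(u_n:n\in\Z)$, and $F$ by its algebraic closure in $K$. Our assumptions are preserved, and by induction we may suppose that $d$ is unchanged.

Put $R=F[x_n:n\in\Z]$. This ring is $\s$-invariant and graded by the degree in $t$. With $m$ and $g$ as in Lemma~\ref{lem:tame}, let $G\in R$ be the product of $g$ with a large power of $t$. Then
\[
\cA:=R[1/G]=F[x_{-m},\dots,x_m,1/G],
\]
and for each $\phi\in R$ the degree of $\s^n\phi$ in these generators is $O(\delta(n))$. A \emph{point} is a multiplicative seminorm $y$ on $\cA$ equal to $|\cdot|_0$ on $F$. We write $\phi(y)$ for the image of $\phi$ in the completed residue field of $y$, and define $h(y)$ as in Lemma~\ref{lem:BW}.

\begin{lem}\label{lem:tail}
For each $\phi\in R$ there is a nondecreasing function $N(h)\geq1$, with $\log N(h)=o(h)$, such that
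\[
|\D^n\phi|_y\le p^{-(d+3)n}
\]
for all points $y$ and all $n\ge N(h(y))$.
\end{lem}

\begin{proof}
Put $\rho_0=p^{d+4}$. For $|\cdot|_0$, the series $\sum_n\binom sn\D^n\phi$ converges on the disc $|s|\le\rho_0$. It is bounded there by $|\phi|_0$, and its value at $n\in\Z$ is $\s^n\phi$. Expand it as $\sum g_iP_i$ in the orthogonal basis $P_i(s)=\prod_{l<i}(s-n_l)$. Then $|g_i|_0\le\rho_0^{-i}|\phi|_0$. Moreover $g_i$ is a divided difference of $\s^{n_0}\phi,\dots,\s^{n_i}\phi$, so it has degree $O(D(i))$. We have
\[
\D^n\phi=\sum_{i\ge n}(\D^nP_i)(0)\,g_i,\qquad(\D^nP_i)(0)\in\Z .
\]
For fixed $n$, the remainder after the $i$-th term is an element of $R$ of degree $O(D(i))$ and of absolute value $O(\rho_0^{-i})$. By Lemma~\ref{lem:BW} it also tends to zero at $y$. Therefore
\[
|\D^n\phi|_y\le\max_{i\ge n}\rho_0^{-i}e^{CD(i)h(y)}.
\]
Finally, as $D(i)=o(i/\log i)$, the inequality $CD(i)h\le i$ holds for all $i$ beyond a threshold $e^{o(h)}$.
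\end{proof}

Fix $r$ with $p\le r\le p^{d+2}$. By Lemma~\ref{lem:tail}, each point $y$ gives a $\s$-equivariant ring homomorphism
\[
R\to\cM_r,\qquad\phi\mapsto\phi_y:=\big((\s^n\phi)(y)\big)_{n\ge0}.
\]
Set $|\phi|_{\hat y}=|\phi_y|_\rho$. This seminorm is multiplicative, equals $|\cdot|_0$ on $F$, and dominates $y$ on $R$. In particular it does not vanish on $G$, so it defines a point $\hat y$.

Suppose that $h\to\infty$ and that $h(y)$ or $h(\hat y)$ is $O(h)$. Apply \eqref{eq:norms} with some $N=e^{o(h)}$ larger than $h^2$ and than the threshold of Lemma~\ref{lem:tail}. For fixed $\phi\in R$ we obtain, uniformly in $y$,
\begin{equation}\label{eq:compare}
|\phi|_{\hat y}\le\|\phi_y\|\le\max\big\{e^{o(h)}|\phi|_{\hat y},\ e^{-h^2}\big\}.
\end{equation}

A point $z$ is \emph{$r$-stable} if there is $\eta<1/r$ such that $|\D\phi|_z\le\eta|\phi|_z$ for all $\phi\in R$. Then $z$ is $\s$-invariant, $\hat z=z$, $\|\phi_z\|=|\phi|_z$, and each $\phi_z$ satisfies the hypothesis on the $b_i$ in Lemma~\ref{lem:index}. Since $|\D a|_\rho\le|a|_\rho/\rho$, the point $\hat y$ is always $(r/p)$-stable.

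\subsection{Limits of stable points}
Fix a nonprincipal ultrafilter on the positive integers. Limits and asymptotic statements in $j$ refer to this ultrafilter. A seminorm $w$ on $R$ is \emph{$r$-admissible} if
\[
|\phi|_w=\lim_j|\phi|_{z_j}^{1/h_j}
\]
for some $r$-stable points $z_j$ and real numbers $h_j\to\infty$, and if
\begin{enumerate}
\item[(i)] $0<|G|_w<1$;
\item[(ii)] $|\phi|_w=1$ for every nonzero $\phi$ in the $F$-span of the $x_n$, $n\ge0$.
\end{enumerate}
Such a seminorm is multiplicative, $\s$-invariant and trivial on $F$. Also $|x_n|_w=1$ for all $n\in\Z$, and $h(z_j)=O(h_j)$.

Let $\Phi$ be a finite family in $R$ on whose members $w$ does not vanish. We call $\Phi$ \emph{independent} if, for every polynomial $Q$ over $F$, the value $|Q(\Phi)|_w$ is the maximum of the values of its monomials. An independent family is algebraically independent over $F$, so it has at most $d+1$ members. We need three lemmas.

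\begin{lem}\label{lem:start}
There is a $p^{d+1}$-admissible seminorm.
\end{lem}

\begin{lem}\label{lem:improve}
Let $p\le r\le p^{d+1}$, let $w$ be $r$-admissible, and let $\Phi$ be a maximal independent family. If $\#\Phi\le d$, then some $(r/p)$-admissible seminorm has an independent family with $\#\Phi+1$ members.
\end{lem}

\begin{lem}\label{lem:residue}
Let $w$ be admissible, with an independent family of $d+1$ members. Then $w$ induces an absolute value on $K$ whose residue field $\bar K$ is finitely generated over $F$, with $\trdeg_F\bar K<d$. The sequence of residues $\bar u_n$ is tame over $F$.
\end{lem}

By Lemma~\ref{lem:start} and at most $d+1$ applications of Lemma~\ref{lem:improve}, we find $w$ as in Lemma~\ref{lem:residue}. Then $\s$ induces an automorphism of $\bar K$, for which $(\bar u_n)$ is a tame cocycle. By (ii), the $\bar u_n$ with $n\ge0$ are linearly independent over $F$. This contradicts the induction hypothesis. So Theorem~\ref{thm:cocycle} follows from the three lemmas, which we now prove.

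\subsection{Proof of Lemma~\ref{lem:start}}
Take $r=p^{d+2}$. We claim that for every $j\ge1$ there is a point $y_j$ such that $t_{y_j}$ has index at least $j$. Otherwise Lemma~\ref{lem:index} gives
\[
|u_n|_y\le r^j\max_{0\le i<j}|u_i|_y
\]
for all $y$ and all $n\ge0$. Let $y$ approach a general point of a prime divisor on a normal projective model of $K/F$. We see that the poles of all the $u_n$, $n\ge0$, are bounded by those of $u_0,\dots,u_{j-1}$. This contradicts linear independence and proves the claim.

Put $z_j=\hat y_j$ and $h_j=h(z_j)$. Multiplying the coordinate $t$ of $y_j$ by a scalar in some valued extension does not change the index. So we may assume that $|t|_{z_j}=1$, and then $h_j=1+\log^+|1/G|_{z_j}$. As $\|t_{y_j}\|\ge1$ and $|\D^nt|_{y_j}\le|\D^nt|_{z_j}$, Lemma~\ref{lem:tail} shows that $j\le N(h_j)$. Thus $h_j\to\infty$. The limit $w$ is finite on $R$ and satisfies $|G|_w=1/e$.

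A nonzero element in the span of the $x_n$, $n\ge0$, has the form $\phi=\sum_{i\le q}b_i\D^it$ with $b_i\in F$. For $j\ge q$, Lemma~\ref{lem:index} gives $\|\phi_{y_j}\|\ge\max_i|b_i|_0r^{-i}$. By \eqref{eq:compare}, $|\phi|_{z_j}\ge e^{-o(h_j)}$. Hence $|\phi|_w=1$. \qed

\subsection{Proof of Lemma~\ref{lem:improve}}
Let $\psi_1,\dots,\psi_l$ have nonzero $w$-values, and suppose that they are not independent. Then there is a polynomial $Q$ over $F$ whose monomials all have the same value $M>0$ on this family, while $E=Q(\psi_1,\dots,\psi_l)$ satisfies $|E|_w<M$. Take $Q$ of minimal degree with this property. In characteristic zero, minimality gives
\begin{equation}\label{eq:partial}
|\psi_i\,\partial_iQ(\psi_1,\dots,\psi_l)|_w=M\quad\text{whenever $Q$ involves the $i$-th variable.}
\end{equation}
We call $E$ a \emph{relation} for the family, of weight $M_E=M$.

Put
\[
\Psi=\Phi\cup\{x_{-m},\dots,x_m,G\},\qquad\Psi'=\{\s^i\psi:\psi\in\Psi,\ 0\le i\le d\}.
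\]
For $\psi\in\Psi$, choose a relation $E_\psi$ for $(\psi,\s\psi,\dots,\s^{d+1}\psi)$. For $\psi\in\Psi'$, choose a relation $E'_\psi$ for $(\Phi,\psi)$; it necessarily involves $\psi$. Below, $E$ ranges over these finitely many relations. Fix $\gamma>0$ such that $|E|_w<e^{-\gamma}M_E$ for all $E$, and
\begin{equation}\label{eq:irrational}
\gamma\notin\textstyle\sum_{\psi\in\Psi}\Q\log|\psi|_w .
\end{equation}
Write $z=z_j$ and $h=h_j$. We shall move $z$ until some relation reaches the relative size $e^{-\gamma h}$ on the flow line, and show that the elements of $\Psi$ have hardly changed.

\smallskip
\emph{Step 1: moving the point.}
View $z$ as a rational point of $\Spec(\cA\otimes_F\Omega)$, where $\Omega$ is a complete algebraically closed extension of $F$. This variety has dimension $d+1>\#\Phi$. So $z$ lies on an irreducible curve $\Gamma$ on which $\Phi$ is constant. The function
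\[
\varepsilon(y)=\max_{\psi\in\Psi'}|\psi(y)/\psi(z)-1|
\]
is continuous on the Berkovich curve $\Gamma^{\rm an}$, which is path connected~\cite{B}. It is unbounded, because some $x_i$ with $|i|\le m$ is nonconstant on $\Gamma$. Choose a path starting at $z$ and ending when $\varepsilon$ first equals $e^{-\gamma h/2}$. Along it, $h(y)=h(z)=O(h)$. By Lemma~\ref{lem:tail}, the functions $|\phi|_{\hat y}$ and $\|\phi_y-\phi_z\|$ are continuous on the path for every $\phi\in R$.

At the endpoint $y$, pick $\psi\in\Psi'$ realizing $\varepsilon(y)$. Expand $E=E'_\psi$ in powers of $\psi(y)/\psi(z)-1$, with $\Phi$ fixed. By \eqref{eq:partial}, the linear term has size $e^{-\gamma h/2+o(h)}M_E^h$. All other terms are at most $e^{-\gamma h+o(h)}M_E^h$. Hence
\[
|E|_{\hat y}\ge|E|_y>e^{-\gamma h}M_E^h .
\]
At the starting point, $|E|_{\hat z}=|E|_z<e^{-\gamma h}M_E^h$ for every $E$. So there is a first point $y_j$ of the path at which
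\begin{equation}\label{eq:stop}
\max_E|E|_{\hat y_j}M_E^{-h}=e^{-\gamma h}.
\end{equation}
For all $y$ between $z$ and $y_j$ and all $E$, estimate \eqref{eq:compare} yields
\begin{equation}\label{eq:small}
\|E_y\|\le e^{-\gamma h+o(h)}M_E^h .
\end{equation}

\smallskip
\emph{Step 2: the flow line stays close.}
Fix $\psi\in\Psi$. For $y$ between $z$ and $y_j$, put $a=(\psi_y-\psi_z)/\psi(z)\in\cM_r$. We claim that
\begin{equation}\label{eq:shadow}
\|a\|<e^{-\gamma h/3}.
\end{equation}
If not, then by continuity $\|a\|=e^{-\gamma h/3}$ at some such $y$. Write $E=E_\psi=Q(\psi,\dots,\s^{d+1}\psi)$, and define $b_i\in R$ by the identity of operators
\[
\sum_{i=0}^{d+1}\partial_iQ(\psi,\dots,\s^{d+1}\psi)\,\s^i=\sum_{i=0}^{d+1}b_i\D^i .
\]
This change of basis is invertible over $\Z$, so $\max_i|b_i|_w=M_E/|\psi|_w$ by \eqref{eq:partial}. For $c\in F$ we have $c_y=c_z$. Taylor's formula in $\cM_r$ therefore gives
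\[
\Big\|E_y-E_z-\psi(z)\sum_i(b_i)_z\D^ia\Big\|\le e^{o(h)}M_E^h\|a\|^2 .
\]
If $a$ has index at least $d+1$, then Lemma~\ref{lem:index} and \eqref{eq:small} give $\|a\|\le e^{o(h)}\max\{e^{-\gamma h},\|a\|^2\}$. Otherwise $\|a\|\le r^{d+1}\varepsilon(y)\le r^{d+1}e^{-\gamma h/2}$. Both are impossible for large $h$. This proves \eqref{eq:shadow}.

\smallskip
\emph{Step 3: the new limit.}
Set $|\phi|_{w'}=\lim_j|\phi|_{\hat y_j}^{1/h_j}$. Let $\phi$ be a polynomial over $F$ in the $\s^i\psi$, with $\psi\in\Psi$ and $i\ge0$. Let $M$ be the largest $w$-value of its monomials. By \eqref{eq:shadow},
\[
\|\phi_{y_j}-\phi_{z_j}\|\le e^{-\gamma h/3+o(h)}M^h .
\]
Thus $|\phi|_w=M$ implies $|\phi|_{w'}=M$. It follows that $w'$ is $(r/p)$-admissible, that $w'=w$ on $\Psi$, and that $\Phi$ is independent for $w'$.

By \eqref{eq:stop}, some relation satisfies $|E|_{w'}=e^{-\gamma}M_E$. By \eqref{eq:irrational}, no positive power of this number lies in the group generated by the values of $\Phi$. Hence $(\Phi,E)$ is independent for $w'$. \qed

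\subsection{Proof of Lemma~\ref{lem:residue}}
Let $\Phi$ be the given family. The kernel of $w$ meets $F[\Phi]$ trivially, and the domain $R$ is algebraic over $F[\Phi]$. So $w$ is an absolute value on $K(t)$. By independence it is \emph{Abhyankar} over $F$: its rational rank and its residual transcendence degree add up to the transcendence degree. By Abhyankar's inequality the same holds on $K$. By (i), the rational rank $l$ of $w|_K$ is positive, so $\trdeg_F\bar K<d$.

We use local uniformization of Abhyankar valuations \cite[Theorem~1.1]{KK}. It provides a model of $K/F$ on which the center of $w$ is a smooth point of codimension $l$, with regular parameters $\tau_1,\dots,\tau_l$ such that any prescribed finite subset of $K^*$ consists of Laurent monomials in $\tau$ times units. We prescribe $u_{-m},\dots,u_m,g$, together with $l$ elements whose values are multiplicatively independent. Then the $|\tau_i|_w$ are multiplicatively independent. So $w$ is monomial in $\tau$, and $\bar K$ is the residue field of the center.

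Shrink the model to an affine variety $\Spec B$ on which these units are invertible and $\tau$ is part of a system of \'etale coordinates. For some $N=O(\delta(n))$, the element $b=(\tau_1\cdots\tau_l)^Nu_n$ lies in $B$ and has degree $O(\delta(n))$ in fixed generators of $B$. As $|u_n|_w=1$, the residue $\bar u_n$ is the value at the center of
\[
(N!)^{-l}\,(\partial_{\tau_1}\cdots\partial_{\tau_l})^Nb .
\]
Each derivation $\partial_{\tau_i}$ of $B$ raises degrees by at most a constant. Hence $\bar u_n$ has degree $O(\delta(n))$ in the residues of the generators. \qed

\begin{rmk}\label{rmk:log}
The flow exists as soon as $D(i)=o(i)$. The stronger assumption is needed only for \eqref{eq:compare}, where it absorbs the factor $pN$ of \eqref{eq:norms}.
\end{rmk}

\section{A rank one estimate}\label{sec:rank}

In this section, implicit constants depend only on $d$.

\begin{thm}\label{thm:rank}
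Let $A,B$ be K\"ahler forms on a compact connected manifold of dimension $d$, let $1\le k\le d-1$, and put $D_i=\int A^iB^{d-i}$. Let $\alpha$ and $\beta$ be smooth closed real forms of bidegrees $(k,k)$ and $(d-k,d-k)$, with $|\alpha|_A\le1$ and $|\beta|_B\le1$ pointwise. Then
\[
\int\alpha\beta=\frac1{D_k}\int\alpha B^{d-k}\int A^k\beta+O\big(\sqrt{D_{k-1}D_{k+1}}\big).
\]
\end{thm}

Put $\Theta=A^{k-1}B^{d-k-1}$. At each point, consider the form $q(P,P')=PP'\Theta$ on real $(1,1)$-forms, where top forms are identified with numbers by means of a volume form. By Alexandrov's theorem on mixed discriminants (see~\cite{G}), $q$ is nondegenerate with exactly one positive eigenvalue. So there are unique smooth real $(1,1)$-forms $\alpha',\beta'$ with
\[
\alpha'\Theta=\alpha B^{d-k-1},\qquad\beta'\Theta=\beta A^{k-1}.
\]
The proof rests on two lemmas of linear algebra.

\begin{lem}\label{lem:lorentz}
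Let $q$ be a real symmetric bilinear form with exactly one positive eigenvalue. Let $A,B$ be vectors with $q(A,A),q(A,B),q(B,B)>0$, and put $\cC=\{x:q(x,x)\ge0,\ q(x,B)\ge0\}$. If $cA\pm x$ and $cB\pm y$ lie in $\cC$, then
\[
\Big|q(x,y)-\frac{q(x,B)\,q(A,y)}{q(A,B)}\Big|\le4c^2\sqrt{q(A,A)\,q(B,B)} .
\]
\end{lem}

\begin{lem}\label{lem:cone}
There is a constant $c=c(d)$ such that, at every point, $cA\pm\alpha'$ and $cB\pm\beta'$ lie in the cone $\cC$ of the form $q(P,P')=PP'\Theta$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
At a given point, choose coordinates with $B=\sum e_i$ and $A=\sum a_ie_i$, where $e_i=\sqrt{-1}\,dz_i\wedge d\bar z_i$ and $a_1\ge\dots\ge a_d>0$. Put $a_I=\prod_{i\in I}a_i$ and $I_0=\{1,\dots,k\}$. The coefficients of $\alpha$ satisfy $\alpha_{IJ}=O(\sqrt{a_Ia_J})$. For $(I,J)\ne(I_0,I_0)$ this is $O(\kappa)$, where
\[
\kappa=a_{I_0}\sqrt{a_{k+1}/a_k}\asymp\sqrt{q(A,A)\,q(B,B)}
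\]
if the volume form is a fixed multiple of $B^d$. Thus $\alpha$ is a multiple of $A^k$ plus a form with coefficients $O(\kappa)$. Since $A^k\beta=O(A^kB^{d-k})$, we get
\[
\alpha\beta=\frac{(\alpha B^{d-k})(A^k\beta)}{A^kB^{d-k}}+O(\kappa).
\]
By the two lemmas, $q(\alpha',\beta')$ satisfies the same estimate. Put $Q(P,P')=\int PP'\Theta$. Integrating and using the Cauchy--Schwarz inequality, we obtain
\[
\int\alpha\beta=Q(\alpha',\beta')+O\big(\sqrt{D_{k-1}D_{k+1}}\big).
\]

Now let $P$ lie in the span of $A,B,\alpha',\beta'$, with $Q(P,A)=0$. The form $P\Theta$ is closed, although $P$ need not be. This suffices for the usual proof of the Hodge index theorem~\cite{G}. Indeed, since $A\Theta$ is closed and strictly positive, we can solve the elliptic equation $(P+dd^c\varphi)A\Theta=0$. Then
\[
Q(P,P)=\int(P+dd^c\varphi)^2\Theta\le0 .
\]
So $Q$ has exactly one positive eigenvalue on this span. By Lemma~\ref{lem:cone}, we may apply Lemma~\ref{lem:lorentz} to $Q$ with $x=\alpha'$ and $y=\beta'$. The theorem follows.
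\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lorentz}]
The cone $\cC$ is convex, and $q$ is negative semidefinite on $B^\perp$. Choose $\xi,\eta\in\R$ such that $x_0=x-\xi A$ and $y_0=y-\eta B$ lie in $B^\perp$. Then $|\xi|,|\eta|\le c$, so $2cA\pm x_0\in\cC$. Adding the squares of these two vectors gives $|q(x_0,x_0)|\le4c^2q(A,A)$. Likewise $|q(y_0,y_0)|\le4c^2q(B,B)$. The quantity to be estimated is $|q(x_0,y_0)|$, and the Cauchy--Schwarz inequality on $B^\perp$ concludes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cone}]
By symmetry we need only treat $\alpha'$. In the coordinates above, normalize the volume form so that
\[
q(P,P)=\sum_{i\ne j}c_{ij}\big(P_{ii}P_{jj}-|P_{ij}|^2\big),
\]
where $c_{ij}$ is the elementary symmetric function of degree $k-1$ in the $a_l$ with $l\ne i,j$. The bound on the $\alpha_{II}$ gives $q(\alpha',A)=O(q(A,A))$. Decomposing $\alpha'$ along $A$ and $A^\perp$, we see that it is enough to prove
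\[
q(\alpha',P)=O(N)\quad\text{for all }P\in A^\perp,\qquad\text{where }N=\sqrt{q(A,A)\,|q(P,P)|}.
\]
The diagonal and off-diagonal parts of $P$ are orthogonal and both lie in $A^\perp$, so we treat them separately. For $i\ne j$, the coefficient of $P_{ij}$ in $q(\alpha',P)=\alpha B^{d-k-1}P$ is $O(c_{ij}\sqrt{a_ia_j})$. Since $c_{ij}a_ia_j\le q(A,A)$, this settles the off-diagonal part.

Let now $P=\sum p_ie_i$. For $\#I=k$, put $\ell_I=\sum_{i\notin I}p_i$. Then
\[
\sum_Ia_I\ell_I=0,\qquad q(\alpha',P)=O\Big(\sum_Ia_I|\ell_I|\Big).
\]
The vector $a_ie_i$ is isotropic, and $0\le q(a_ie_i,A)\le q(A,A)$. Projecting it to $A^\perp$, we find that
\[
b_i:=q(a_ie_i,P)=\sum_{I\ni i}a_I\ell_I\quad\text{satisfies}\quad|b_i|\le N .
\]
Choose $I$ at random with probability $a_I/Z$, where $Z=\sum_Ia_I$. For $i\ne j$, let $\pi_{ij}$ be the probability that $i\in I$ and $j\notin I$, and let $-\gamma_{ij}$ be the covariance of the events $i\in I$ and $j\in I$. Since $\ell_I$ has mean zero and $\#I$ is constant,
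\[
b_i=Z\sum_{j\ne i}\gamma_{ij}(p_j-p_i).
\]
Newton's inequality for the variables $a_l$, $l\ne i,j$, gives $\gamma_{ij}\ge\pi_{ij}\pi_{ji}/k$. Summing the $b_i$ over a sublevel set of $i\mapsto p_i$ leaves only nonnegative terms. Hence $Z\gamma_{ij}|p_i-p_j|\le dN$ for all $i\neq j$.

If $i\in I_0\setminus I$ and $j\in I\setminus I_0$, then $\pi_{ij}\ge a_{I_0}/Z\ge\binom dk^{-1}$ and $\pi_{ji}\ge a_I/Z$. Thus $a_I|p_i-p_j|=O(N)$, and so $a_I|\ell_I-\ell_{I_0}|=O(N)$ for every $I$. From $\sum a_I\ell_I=0$ we get $Z|\ell_{I_0}|=O(N)$. Therefore $\sum a_I|\ell_I|=O(N)$, as required.
\end{proof}

\section{Invariant classes -- Proof of Theorem C}\label{sec:inv}

Put $\la=\la_k$, $\alpha_0=\omega^k$, $\beta_0=\omega^{d-k}$, and
\[
K_n(\alpha,\beta)=(f^n)^*\alpha\cdot\beta,\quad d_n=\deg_k(f^n),\quad e_n=\sqrt{\deg_{k-1}(f^n)\deg_{k+1}(f^n)} .
\]
By Dinh and Sibony~\cite{DS}, the degrees are submultiplicative up to a constant, and a change of K\"ahler model alters them by a bounded factor. Hence $K_n(\alpha,\beta)=O(d_n)$, $d_n\ge c\la^n$ and $e_{n+m}=O(e_ne_m)$. By \eqref{eq:gap}, the series $\sum e_m\la^{-m}$ converges, so
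\begin{equation}\label{eq:sum}
\sum_{m\ge n}e_m\la^{-m}=O(e_n\la^{-n}).
\end{equation}
We also have
\begin{equation}\label{eq:shift}
K_n(f^*\alpha,\beta)=K_{n+1}(\alpha,\beta),\qquad K_n(\alpha,f^*\beta)=\la_dK_{n-1}(\alpha,\beta).
\end{equation}
In particular $d_{n+1}\asymp d_n$.

Represent $\alpha,\beta,\alpha_0,\beta_0$ by smooth closed forms on one model $X'$, and fix a K\"ahler form there. On a K\"ahler resolution of the graph of $f^n:X'\dto X'$, let $A$ and $B$ be its pullbacks from the target and the source. Add to both a small K\"ahler form, apply Theorem~\ref{thm:rank}, and let this form tend to zero. We find that the $2\times2$ matrix of $K_n$ on $\{\alpha_0,\alpha\}\times\{\beta_0,\beta\}$ is within $O(e_n)$ of a matrix of rank at most one. Its determinant is therefore $O(d_ne_n)$. In terms of the bounded sequences $\theta_n^-(\alpha)=K_n(\alpha,\beta_0)/d_n$ and $\theta_n^+(\beta)=K_n(\alpha_0,\beta)/d_n$, this reads
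\begin{equation}\label{eq:product}
K_n(\alpha,\beta)=d_n\,\theta_n^-(\alpha)\,\theta_n^+(\beta)+O(e_n).
\end{equation}

Apply \eqref{eq:product} first with $\alpha=f^*\alpha_0$, and then with $\beta=f^*\beta_0$. By \eqref{eq:shift},
\[
\theta^+_{n+1}(\beta)-\theta^+_n(\beta)=O(e_n\la^{-n}),\qquad\theta^-_{n-1}(\alpha)-\theta^-_n(\alpha)=O(e_n\la^{-n}).
\]
By \eqref{eq:sum}, the forms $\theta_n^\pm$ converge pointwise to linear forms $\theta^\pm$, with error $O(e_n\la^{-n})$. Clearly $\theta^-(\alpha_0)=\theta^+(\beta_0)=1$.

In particular $d_{n+1}/d_n=\theta_n^-(f^*\alpha_0)$ converges at this rate, and its limit must be $\la$. Using \eqref{eq:sum} again, we get $d_n=C\la^n+O(e_n)$ with $C>0$. Substituting in \eqref{eq:product} and absorbing $C$ into $\theta^+$ gives the expansion in Theorem~C. The invariance of $\theta^\pm$ follows from \eqref{eq:shift}.

Finally, assume that $f$ is holomorphic. On $H^{k,k}(X,\R)$ we then have $(f^*)^n=\la^n\Pi+O(e_n)$, where $\Pi$ has rank one. As a limit of the powers of $f^*/\la$, the operator $\Pi$ is a projection with $f^*\Pi=\Pi f^*=\la\Pi$. On $\ker\Pi$, the spectral radius of $f^*$ is at most $\lim e_n^{1/n}=\sqrt{\la_{k-1}\la_{k+1}}$. This proves Corollary~D.

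\end{document}
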